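\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\numberwithin{equation}{section}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\N}{\mathbb{N}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}

\title[Quantized gelation for critical coagulation--fragmentation]
{Quantized gelation for the critical\\ coagulation--fragmentation equation}
\author{Claude}
\date{Autonomous unpublished manuscript}


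\begin{document}

\begin{abstract}
We consider the coagulation--fragmentation equation with kernels
$a(s,\hat s)=s\hat s$ and $b(s,\hat s)=1$. Van (arXiv:2607.02293) recently
proved that data of mass $m\le1$ with finite zeroth and second moments generate
a global mass-conserving solution. No such solution exists for $m>1$. We solve
the Cauchy problem globally for every initial measure of finite mass $m$, with
no other moment assumption. There is exactly one weak solution with
nonincreasing mass, and its mass is a step function: it drops
$\lceil m\rceil-1$ times, \emph{each time by exactly $1$}. The same holds for the
discrete equation, which settles the discrete critical-mass conjecture. For
break-up at rate $a_0s$ into a finite mean number $N$ of fragments, with an
arbitrary self-similar daughter distribution, we show that the critical mass and
the size of each drop both equal $2a_0(N-1)$. For the constant kernel and every
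$m<1$ we also prove convergence to a unique self-similar profile, or to a unique
equilibrium in the discrete case.
\end{abstract}

\maketitle

\section{Introduction}

Let $c(s,t)\ge0$ be the density at time $t$ of clusters of size $s>0$, in a
population whose clusters merge in pairs and split in two. Given a symmetric
coagulation kernel $a$ and a symmetric fragmentation kernel $b$, the density
obeys
\begin{equation}\label{eq:CF}
\partial_tc=Q_c(c)+Q_f(c),
\end{equation}
where
\begin{align*}
Q_c(c)(s)&=\frac12\int_0^sa(y,s-y)c(y)c(s-y)\dd y-c(s)\int_0^\infty a(s,y)c(y)\dd y,\\
Q_f(c)(s)&=-\frac12c(s)\int_0^sb(s-y,y)\dd y+\int_0^\infty b(s,y)c(s+y)\dd y .
\end{align*}
General references are \cite{BallCarr,BLL}.

Each reaction preserves mass, but the total mass can still decrease, because
clusters may reach infinite size in finite time. This is \emph{gelation}. For
$a=s\hat s$ and $b=1$ the two operators scale in the same way, and the initial
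mass $m$ decides whether gelation occurs \cite{EMP,ELMP}. Vigil and
Ziff~\cite{VZ} predicted the threshold $m=1$. Under additional moment
assumptions, global mass-conserving solutions were constructed by
Lauren\c{c}ot~\cite{Lau} for $m<1/(4\log2)$, by Tran and Van~\cite{TV} for
$m<\frac12$, and recently by Van~\cite{Van} for $m\le1$.

These results leave open how mass is lost when $m>1$, and whether the solution
continues uniquely afterwards. We answer both questions, for all data of finite
mass. The critical mass turns out to be the exact amount lost at each gelation
event, and no mass is lost between events. This differs from pure multiplicative
coagulation, where the mass decays continuously after the gelation time (see
\cite{BLL}). Our proof does not use the Bernstein transform, on which
\cite{TV,Van} rely, and so it also covers the discrete equation and multiple
fragmentation.

\subsection{The critical case and its mass measure}
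Consider first the kernels
\begin{equation}\label{eq:kernels}
a(s,\hat s)=s\hat s,\qquad b(s,\hat s)=1 .
\end{equation}
For nonnegative measures $c_t$ on $(0,\infty)$ we write
\[
m_k(t)=\int s^k\,c_t(\mathrm ds),\qquad \mu_t(\mathrm ds)=s\,c_t(\mathrm ds).
\]
The \emph{mass measure} $\mu_t$ determines $c_t$, and we refer to either one as
the solution. For a finite measure $\mu$ and a bounded Borel function $\phi$, set
\begin{equation}\label{eq:Q}
\begin{split}
\cQ(\mu)[\phi]={}&\frac12\iint\bigl(\phi(s+\hat s)-\phi(s)-\phi(\hat s)\bigr)
\,\mu(\mathrm ds)\,\mu(\mathrm d\hat s)\\
&+\iint\bigl(\phi(zs)-z\phi(s)\bigr)\,B_s(\mathrm dz)\,\mu(\mathrm ds).
\end{split}
\end{equation}
For the kernels \eqref{eq:kernels}, $B_s$ is Lebesgue measure on $(0,1)$.

\begin{definition}\label{def:weak}
Let $I$ be a time interval. A measurable family $(c_t)_{t\in I}$ of nonnegative
measures with locally bounded mass $m_1$ is a \emph{weak solution} if
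\begin{equation}\label{eq:weak}
\int\phi\dd c_t-\int\phi\dd c_\tau=\int_\tau^t\cQ(\mu_\sigma)[\phi]\dd\sigma
\qquad(\tau,t\in I)
\end{equation}
for every bounded Lipschitz function $\phi$ on $[0,\infty)$ with $\phi(0)=0$. It
is \emph{admissible} if $m_1$ is nonincreasing, \emph{mass-conserving} if $m_1$
is constant, and \emph{global} if $I=[0,\infty)$.
\end{definition}

This is the notion of weak solution in \cite{TV,Van}, integrated in time. The two
forms agree for mass-conserving solutions (see Section~\ref{sec:truncated}).
Admissibility forbids the injection of mass from infinity, a familiar source of
spurious solutions. For instance, $e^{t/2}(1+s)^{-3}$ solves
$\partial_tc=Q_f(c)$.

The formal choice $\phi\equiv1$ gives the balance law of \cite{VZ},
\begin{equation}\label{eq:zeroth}
m_0'=\tfrac12\,m_1(1-m_1).
\end{equation}
Our main theorem says that the root $1$ of this polynomial governs the whole
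evolution of the mass.

\begin{theorem}\label{thm:main}
Let $c_0$ be any nonnegative measure on $(0,\infty)$ with
$m_1(0)=m\in(0,\infty)$. Then \eqref{eq:CF} with the kernels \eqref{eq:kernels}
has a unique global admissible solution starting from $c_0$. With
$n=\lceil m\rceil-1$, there are times $0<T_1<\dots<T_n<\infty$ such that
\[
m_1(t)=m-\#\{k:T_k\le t\}\qquad\text{for all }t\ge0 .
\]
In particular, the solution conserves mass if $m\le1$. If $m>1$, it gels exactly
$n$ times, loses mass exactly $1$ each time, and keeps the mass $m-n\in(0,1]$
forever.
\end{theorem}

\subsection{The known results}
The closest earlier result is the main theorem of \cite{Van}, whose uniqueness
and non-existence parts come from \cite{TV} (see also \cite{BLL}):
\begin{quote}
\emph{For the kernels \eqref{eq:kernels}, if $m\le1$, $m_0(0)<\infty$ and
$m_2(0)<\infty$, there is a unique global mass-conserving solution. If $m>1$
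there is none.}
\end{quote}
For general $m$ and $m_2(0)<\infty$, a mass-conserving solution was constructed
for a short time in \cite{TVlocal}. For $m\le1$, Theorem~\ref{thm:main} removes
both moment hypotheses and enlarges the uniqueness class. For $m>1$, we know of
no earlier theorem giving the amount of mass lost or uniqueness after gelation.

For the discrete equation, Jang and Tran~\cite{JT} proved existence of global
mass-conserving solutions for $m<\frac12$ and $m_2(0)<\infty$, uniqueness for
$m\le1$, and non-existence for $m>1$. Existence for $\frac12\le m\le1$ is the
remaining part of their Conjecture~1, and is recorded as open in \cite{Van}.
Ben-Naim and Krapivsky~\cite{BK} studied the same model formally and
numerically, and their work points to a discontinuous gelation transition. They
consider a large finite system whose giant clusters keep reacting, whereas in
\eqref{eq:CF} the lost mass is inert.

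Now let $a=s\hat s$, and let clusters break at rate $a_0s$ with a self-similar
daughter distribution $B$. Lauren\c{c}ot constructed mass-conserving
solutions~\cite{Lau} and self-similar solutions~\cite{LauSS} when
\[
m<\frac{a_0}{\log2}\int_0^1z\,|\log z|\,B(z)\dd z .
\]
For $B(z)=(p+2)z^p$ with $-1<p\le0$, gelation is known when $m>2a_0/(p+1)$; see
\cite{BLL} and the introduction of \cite{Lau}. Theorem~\ref{thm:general} closes
the gap between these two bounds for the Cauchy problem. For $p=-1$ there are
infinitely many fragments and mass-conserving solutions exist for every
$m$~\cite{LvR}. We do not treat infinitely many fragments here.

None of the results just quoted is used in our proofs.

\subsection{Standing hypotheses on the fragmentation}
The set of sizes $E$ is either $(0,\infty)$ or $\N=\{1,2,\dots\}$. We regard
measures on $E$ as measures on $(0,\infty)$ carried by $E$. Narrow convergence
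means convergence against bounded continuous functions. We use
Definition~\ref{def:weak} for measures on $E$, with a general family
$(B_s)_{s\in E}$ in \eqref{eq:Q}. Thus a cluster of size $s$ produces fragments
of relative size $z$ at rate $sB_s(\mathrm dz)$.

\begin{assumption}\label{ass:B}
The $B_s$ are nonnegative measures on $(0,1)$ with the following properties.
\begin{enumerate}[label=\textup{(B\arabic*)},leftmargin=3.2em]
\item\label{B1} $B_s$ is carried by $\{z:zs\in E\}$, the map $s\mapsto B_s$ is
narrowly continuous, and $\beta:=\sup_sB_s((0,1))<\infty$.
\item\label{B2} As $s\to\infty$, $B_s$ converges narrowly to a nonzero measure
$B_\infty$ on $(0,1)$.
\item\label{B3} For all $s\in E$,
\[
\kappa(s):=2\int(1-z)\,B_s(\mathrm dz)\ \le\ m_*:=2\int(1-z)\,B_\infty(\mathrm dz).
\]
\end{enumerate}
\end{assumption}

These hypotheses are in force throughout. We call the fragmentation
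\emph{monotone} if, in addition, $\kappa$ is nondecreasing and, for each $r>0$,
\[
\Gamma_r(s):=s\int_{(0,r/s]}z\,B_s(\mathrm dz)
\quad\text{is nonincreasing in }s\in E\cap(r,\infty).
\]
There are three main examples.
\begin{enumerate}[label=\textup{(E\arabic*)},leftmargin=3.2em]
\item\label{E1} \emph{The kernels \eqref{eq:kernels}.} Here $\kappa\equiv m_*=1$
and $\Gamma_r(s)=r^2/(2s)$, so the fragmentation is monotone.
\item\label{E2} \emph{The discrete equation of \cite{JT}.} Here $E=\N$ and
$B_j=j^{-1}\sum_{1\le i<j}\delta_{i/j}$. Then $\kappa(j)=1-1/j$, $m_*=1$ and
$\Gamma_r(j)=j^{-1}\sum_{1\le i\le r}i$, so the fragmentation is monotone.
\item\label{E3} \emph{Multiple fragmentation at rate $a_0s$.} Here
$E=(0,\infty)$ and $B_s=a_0B$, where $a_0>0$ and $B$ is any measure with
$\int z\dd B=1$ and a finite mean number of fragments $N=B((0,1))$. Then
$m_*=2a_0(N-1)$. If $B$ has a density, $\Gamma_r(s)$ is $a_0r$ times the mean of
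$zB(z)$ over $(0,r/s)$. The fragmentation is therefore monotone when $zB(z)$ is
nondecreasing. This includes $B(z)=(p+2)z^p$ for all $p>-1$, with
$m_*=2a_0/(p+1)$.
\end{enumerate}

Theorem~\ref{thm:main} is the case \ref{E1} of the following statement.

\begin{theorem}\label{thm:general}
Let $c_0$ be a nonnegative measure on $E$ of mass $m\in(0,\infty)$, and put
$n=\lceil m/m_*\rceil-1$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is a global admissible solution starting from $c_0$.
\item For every such solution there are times $0<T_1<\dots<T_n<\infty$ with
\[
m_1(t)=m-m_*\,\#\{k:T_k\le t\}\qquad\text{for all }t\ge0 .
\]
In particular, mass is conserved if and only if $m\le m_*$.
\item The solution is unique if the fragmentation is monotone. Without
monotonicity, it is unique if $m\le m_*$ and $\int s\log(1+s)\dd c_0<\infty$.
\end{enumerate}
\end{theorem}

The case \ref{E2} proves Conjecture~1 of \cite{JT}, without its second-moment
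hypothesis. For non-monotone fragmentation we do not know whether uniqueness
holds beyond the case in (iii).

\subsection{Main idea}
Suppose that mass is conserved before time $T$ and that an amount $\Delta$ is
lost at time $T$. A cluster of size $s$ reacts at rate $O(s)$. Hence, during the
window $[T-1/r,T]$, a cluster of size $O(r)$ has a probability bounded below of
surviving unchanged until $T$. Since $\mu_T$ is a finite measure, almost no mass
can sit at sizes comparable to $r$ during this window when $r$ is large. The mass
thus splits into a part $m-\Delta$ far below $r$ and a part $\Delta$ far above
$r$. The test function $\min\{s/r,1\}$ counts the clusters of the second part, and
\eqref{eq:zeroth} applies to that part alone. In the limit $r\to\infty$ it gives
\[
\Delta\,(m_*-\Delta)=0 .
\]

Two more ingredients are needed. First, every datum of finite mass conserves its
mass for a short time. This excludes gradual loss and lets us restart after a
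jump. Second, the flow preserves the order of the tails $\mu_t((r,\infty))$ and
contracts a weighted $L^1$ distance between them. This gives uniqueness.

Several of the tools have precedents. Truncated moments are standard in the study
of gelation~\cite{EMP}. The short-time estimate is a localized and averaged form
of the $s\log s$ estimate of \cite{Lau}. Distances between tails were used for
uniqueness in coagulation by Fournier and Lauren\c{c}ot~\cite{FL}, and the
passage from order preservation to contraction follows Crandall and
Tartar~\cite{CT}. The uniqueness proof without monotonicity is a total variation
argument in the manner of Norris~\cite{Norris}.

\subsection{The Keller--Segel analogy}
Van~\cite{Van} observed a resemblance between \eqref{eq:CF} and the planar
Keller--Segel equation, with $m=1$ in the role of $8\pi$.
Theorem~\ref{thm:main} is the counterpart of the quantization of collapsing mass
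for that equation. The strategy of combining a small-mass regularity estimate
with a localized moment identity is borrowed from the work of Senba and
Suzuki~\cite{SS,Suzuki}.

\subsection{Organization}
Section~\ref{sec:truncated} derives the equation for the truncated mass, and
Section~\ref{sec:jump} uses it to compute the size of a jump.
Section~\ref{sec:local} contains the local theory for data of finite mass, and
Section~\ref{sec:unique} the uniqueness estimates. Theorems~\ref{thm:main}
and~\ref{thm:general} are proved in Section~\ref{sec:proof}.
Section~\ref{sec:large} describes the large-time behaviour below the critical
mass.

\section{The equation for the truncated mass}\label{sec:truncated}

We write $\|\cdot\|$ for the total variation norm, $x\wedge y=\min\{x,y\}$, and
\[
H_\mu(r)=\mu((r,\infty)),\qquad H_t=H_{\mu_t}.
\]
When all masses are at most $m$, we put
\[
\Lambda=m+\beta,\qquad L=\tfrac32m^2+2\beta m .
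\]

\begin{lemma}\label{lem:basic}
Let $c$ be a weak solution with $m_1\le m$. Then \eqref{eq:weak} holds for every
Borel function with $|\phi(s)|\le C(s\wedge1)$, and
\begin{equation}\label{eq:TV}
\|c_t-c_\tau\|\le L\,|t-\tau| .
\end{equation}
Moreover, for $\tau\le t$ and every Borel set $A\subset(0,R]$,
\begin{equation}\label{eq:survive}
\mu_t(A)\ge e^{-\Lambda R(t-\tau)}\mu_\tau(A).
\end{equation}
\end{lemma}

\begin{proof}
Formula \eqref{eq:Q} defines a signed measure $\cQ(\mu_\sigma)$ of norm at most
$L$. Testing \eqref{eq:weak} with $C_c^1((0,\infty))$ shows that
$c_t-c_\tau=\int_\tau^t\cQ(\mu_\sigma)\dd\sigma$ as Radon measures. This gives the
first two claims. For $\phi=s\one_A$, dropping the nonnegative terms in
\eqref{eq:Q} gives
\[
\frac{\mathrm d}{\mathrm dt}\mu_t(A)\ge-(m+\beta)\int_As\dd\mu_t
\ge-\Lambda R\,\mu_t(A)\qquad\text{for a.e.\ }t,
\]
and \eqref{eq:survive} follows.
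\end{proof}

By \eqref{eq:TV}, the restriction of $\mu_t$ to any $(0,R]$ is continuous in $t$
for the norm $\|\cdot\|$. If the mass is constant, $\mu_t$ itself is therefore
continuous. In that case the integrand in \eqref{eq:weak} is continuous, and the
equation holds in the differential form used in \cite{TV,Van,JT}.

For $r>0$ define the \emph{truncated mass}
\[
G_r(\mu)=\int\Bigl(1\wedge\frac rs\Bigr)\,\mu(\mathrm ds),
\]
which increases to $\mu(E)$ as $r\to\infty$. The test function $\phi(s)=s\wedge r$
gives
\begin{equation}\label{eq:G}
G_r(\mu_t)-G_r(\mu_\tau)=r\int_\tau^t(\cF_r-\cC_r)(\mu_\sigma)\dd\sigma .
\end{equation}
Here
\begin{align*}
\cC_r(\mu)&=\frac12\iint\chi\Bigl(\frac sr,\frac{\hat s}r\Bigr)
\,\mu(\mathrm ds)\,\mu(\mathrm d\hat s),
&\chi(x,y)&=\bigl((x\wedge1)+(y\wedge1)-1\bigr)_+,\\
\cF_r(\mu)&=\int f_r\dd\mu,
&f_r(s)&=\one_{\{s>r\}}\int\Bigl(\Bigl(\frac{zs}r\wedge1\Bigr)-z\Bigr)B_s(\mathrm dz).
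\end{align*}

We have $0\le\chi(x,y)\le x\wedge y\wedge1$. Also $\chi=1$ if $x,y\ge1$, and
$\chi=0$ if $x,y\le\frac12$. Hence, if $\mu(E)\le m$,
\begin{equation}\label{eq:Cbounds}
\tfrac12H_\mu(r)^2\le\cC_r(\mu)\le\tfrac12m^2,\qquad
\cC_r(\mu)\le H_\mu(r/2)\int\Bigl(\frac sr\wedge1\Bigr)\,\mu(\mathrm ds).
\end{equation}
The integrand defining $f_r$ lies in $[0,1-z]$, so \ref{B3} gives
\begin{equation}\label{eq:Fupper}
0\le f_r\le\tfrac12m_*,\qquad 0\le\cF_r(\mu)\le\tfrac12m_*H_\mu(r).
\end{equation}
For $\lambda>1$ we also have
\begin{equation}\label{eq:Flower}
f_r(s)\ge\omega_s(\lambda):=\int\bigl((\lambda z\wedge1)-z\bigr)B_s(\mathrm dz)
\qquad\text{if }s>\lambda r .
\end{equation}
By \ref{B2}, $\omega_s(\lambda)\to\omega_\infty(\lambda)>0$ as $s\to\infty$. By
monotone convergence, $\omega_\infty(\lambda)\to\frac12m_*$ as
$\lambda\to\infty$.

The next lemma evaluates these quantities when there is no mass at scale $r$.

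\begin{lemma}\label{lem:twoscale}
Let $\nu_r$ be measures on $E$ of mass $m$, defined for large $r$. Suppose that
$H_{\nu_r}(\lambda r)\to\Delta$ as $r\to\infty$, for every $\lambda>0$. Then
\[
G_r(\nu_r)\to m-\Delta,\qquad
(\cF_r-\cC_r)(\nu_r)\to\tfrac12\Delta(m_*-\Delta).
\]
\end{lemma}

\begin{proof}
The images of $\nu_r$ under $s\mapsto s/r$ converge narrowly on the compact space
$[0,\infty]$ to $(m-\Delta)\delta_0+\Delta\delta_\infty$. The functions
$1\wedge x^{-1}$ and $\chi$ extend continuously to $[0,\infty]$ and
$[0,\infty]^2$, with $\chi(0,\cdot)=0$ and $\chi(\infty,\infty)=1$. Hence
$G_r(\nu_r)\to m-\Delta$ and $\cC_r(\nu_r)\to\frac12\Delta^2$. By
\eqref{eq:Fupper} and \eqref{eq:Flower},
\[
\omega_\infty(\lambda)\,\Delta\le\liminf_{r\to\infty}\cF_r(\nu_r)
\le\limsup_{r\to\infty}\cF_r(\nu_r)\le\tfrac12m_*\Delta
\]
for every $\lambda>1$. Let $\lambda\to\infty$.
\end{proof}

\section{The size of a jump}\label{sec:jump}

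\begin{proposition}[Quantization]\label{prop:jump}
Let $0<T<\infty$, and let $c$ be a weak solution on $[0,T]$ with $m_1(t)=m>0$ for
all $t<T$. Then $m_1(T)>0$, and either $m_1(T)=m$ or $m_1(T)=m-m_*$.
\end{proposition}

\begin{proof}
Since $\mu_t((0,R])$ is continuous in $t$ for each $R$, we have $m_1(T)\le m$. By
\eqref{eq:survive}, $m_1(T)\ge e^{-\Lambda RT}\mu_0((0,R])>0$ for large $R$. Put
$\Delta=m-m_1(T)$.

\emph{Step 1. Separation of scales.}
Fix $\theta\in(0,1]$, $\lambda>0$ and $R>0$. For large $r$, apply
\eqref{eq:survive} to $A=(R,\lambda r]$ between the times $T-\theta/r$ and $T$.
This gives
\[
\mu_{T-\theta/r}((R,\lambda r])\le e^{\Lambda\lambda}H_T(R).
\]
Also $\mu_{T-\theta/r}((0,R])\to\mu_T((0,R])$ as $r\to\infty$. So every limit point
of $\mu_{T-\theta/r}((0,\lambda r])$ lies between $\mu_T((0,R])$ and
$\mu_T((0,R])+e^{\Lambda\lambda}H_T(R)$. Both bounds tend to $m_1(T)$ as
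$R\to\infty$. Since $\mu_{T-\theta/r}$ has mass $m$, we conclude that
\begin{equation}\label{eq:separation}
\lim_{r\to\infty}H_{T-\theta/r}(\lambda r)=\Delta
\qquad\text{for all }\theta\in(0,1],\ \lambda>0 .
\end{equation}

\emph{Step 2. The balance law.}
On the window $[T-1/r,T]$, identity \eqref{eq:G} reads
\[
G_r(\mu_T)-G_r(\mu_{T-1/r})=\int_0^1(\cF_r-\cC_r)(\mu_{T-\theta/r})\dd\theta .
\]
Let $r\to\infty$. The first term on the left tends to $m_1(T)=m-\Delta$. So does
the second, by \eqref{eq:separation} and Lemma~\ref{lem:twoscale}. The integrand
on the right is uniformly bounded by \eqref{eq:Cbounds} and \eqref{eq:Fupper}. By
the same lemma, it tends to $\frac12\Delta(m_*-\Delta)$ for each
$\theta\in(0,1]$. Dominated convergence gives $\Delta(m_*-\Delta)=0$.
\end{proof}

Above the critical mass, gelation must occur. For \ref{E1} and \ref{E2} this is
known~\cite{TV,JT}. The following proof covers the general case.

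\begin{proposition}\label{prop:gel}
There is no global mass-conserving solution of mass $m>m_*$.
\end{proposition}

\begin{proof}
Suppose there is one, and put
\[
u(t)=m-G_r(\mu_t)=\int(1-r/s)_+\dd\mu_t\le H_t(r)\le m .
\]
Fix $r$ so small that $u(0)>m_*$. As long as $u>m_*$, \eqref{eq:G},
\eqref{eq:Cbounds} and \eqref{eq:Fupper} give
\[
u'\ge\frac r2H_t(r)\bigl(H_t(r)-m_*\bigr)\ge\frac r2\,u\,(u-m_*)
\qquad\text{a.e.}
\]
Hence $u$ increases for all time, at rate at least $\frac r2u(0)(u(0)-m_*)>0$. This
contradicts $u\le m$.
\end{proof}

\section{Removal of the moment hypotheses}\label{sec:local}

Fix a measure $\mu_0$ on $E$ of mass $m\in(0,\infty)$, and put
\[
U_0(r)=\int(1-r/s)_+\dd\mu_0 .
\]
Then $U_0(r)\le H_0(r)\to0$ as $r\to\infty$. Let $\eta=\frac12\omega_\infty(2)>0$. By
\eqref{eq:Flower} there is $R_0>0$ such that, for every finite measure $\nu$
on $E$,
\begin{equation}\label{eq:eta}
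\cF_r(\nu)\ge\eta\,H_\nu(2r)\qquad(r\ge R_0).
\end{equation}

\subsection{A uniform tail estimate}
We state the estimate so that it applies both to solutions and to their
approximations.

\begin{lemma}\label{lem:tail}
Let $m'\le m$, and let $(\nu_t)_{0\le t\le T}$ be a measurable family of measures on
$E$ of mass at most $m'$. Suppose that $U(r,t):=m'-G_r(\nu_t)$ satisfies
\begin{equation}\label{eq:sub}
U(r,t)\le U_0(r)+r\int_0^t(\cC_r-\cF_r)(\nu_\tau)\dd\tau
\qquad(r>0,\ 0\le t\le T).
\end{equation}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Suppose that $U(\rho,\cdot)\le\eta/32$ on $[0,T]$ for some $\rho>0$, and put
$r_k=4^k\max\{R_0,32m\rho/\eta\}$ for $k\ge0$. Then, for $K\ge1$ and $t\le T$,
\begin{equation}\label{eq:cesaro}
K\,U(r_K,t)+\frac\eta2\int_0^t\sum_{k=0}^{K-1}r_kH_{\nu_\tau}(2r_k)\dd\tau
\le\sum_{k=0}^{K-1}U_0(r_k)+\frac12m^2r_0\,t .
\end{equation}
\item There are $t_0>0$ and sequences $r_K\to\infty$, $\eps_K\to0$, depending only
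on $\mu_0$ and $(B_s)$, such that for $t\le T\wedge t_0$,
\[
U(r_K,t)\le\eps_K,\qquad H_{\nu_t}(2r_K)\le2\eps_K .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The function $U$ is nonincreasing in $r$, and
\begin{equation}\label{eq:UH}
U(r,t)\ge\int(1-r/s)_+\dd\nu_t\ge\tfrac12H_{\nu_t}(2r).
\end{equation}

(i) By \eqref{eq:UH}, $H_{\nu_t}(2\rho)\le\eta/16$. So for $r\ge r_0$,
\[
\int\Bigl(\frac sr\wedge1\Bigr)\dd\nu_t\le\frac{2\rho m}r+H_{\nu_t}(2\rho)\le\frac\eta8 .
\]
Since $r_k=4r_{k-1}$, the bounds \eqref{eq:Cbounds} now give
\[
r_0\,\cC_{r_0}(\nu_t)\le\tfrac12m^2r_0,\qquad
r_k\,\cC_{r_k}(\nu_t)\le\frac\eta2\,r_{k-1}H_{\nu_t}(2r_{k-1})\quad(k\ge1).
\]
On the other hand, $r_k\cF_{r_k}(\nu_t)\ge\eta\,r_kH_{\nu_t}(2r_k)$ by
\eqref{eq:eta}. Thus coagulation at each scale is absorbed by half of the
fragmentation at the previous scale. Sum \eqref{eq:sub} over
$r=r_0,\dots,r_{K-1}$ and use $U(r_k,t)\ge U(r_K,t)$ to obtain \eqref{eq:cesaro}.

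(ii) Choose $\rho$ with $U_0(\rho)\le\eta/64$, and let $t_0=\eta/(32m^2\rho)$. For
$t\le T\wedge t_0$, \eqref{eq:sub} gives
$U(\rho,t)\le\eta/64+\frac12m^2\rho t\le\eta/32$. So (i) applies and yields
\[
U(r_K,t)\le\eps_K:=\frac1K\sum_{k=0}^{K-1}U_0(r_k)+\frac{m^2r_0t_0}{2K}.
\]
Since $U_0(r_k)\to0$, we have $\eps_K\to0$. The bound on the tail follows from
\eqref{eq:UH}.
\end{proof}

\subsection{Local existence and local conservation of mass}

\begin{proposition}\label{prop:local}
Let $t_0$ be as in Lemma~\ref{lem:tail}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is a mass-conserving solution on $[0,t_0]$ starting from $\mu_0$.
\item Every admissible solution on $[0,t_0]$ starting from $\mu_0$ is
mass-conserving.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:G}, an admissible solution satisfies \eqref{eq:sub} with $m'=m$.
Hence $0\le m-m_1(t)\le U(r_K,t)\le\eps_K$ for every $K$, which proves (ii). We
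prove (i) by the usual conservative truncation.

\emph{Step 1. Approximate solutions.}
For large $j\in\N$, let $E_j=E\cap(0,j]$ and $m'=\mu_0(E_j)$. Define $\cQ_j$ by
inserting the factor $\one_{\{s+\hat s\le j\}}$ in the first integral of
\eqref{eq:Q}. Let $X$ be the set of nonnegative measures on $E_j$ of mass $m'$. It
is convex and complete for $\|\cdot\|$. For $\mu\in X$, define a signed measure
$V(\mu)$ on $E_j$ by
\[
\int\psi\dd V(\mu)=\cQ_j(\mu)[s\psi].
\]
The map $V$ is Lipschitz on $X$, the measure $V(\mu)$ has total mass zero, and
$V(\mu)\ge-\Lambda j\mu$. So $\Phi(\mu)=\mu+V(\mu)/(\Lambda j)$ is a Lipschitz map
from $X$ to $X$. Picard iteration for
\[
\mu^j_t=e^{-\Lambda jt}\mu_0|_{E_j}
+\Lambda j\int_0^te^{-\Lambda j(t-\tau)}\Phi(\mu^j_\tau)\dd\tau
\]
stays in $X$ by convexity, and gives a global solution of
$\partial_t\mu^j_t=V(\mu^j_t)$.

\emph{Step 2. Compactness.}
Since $\chi\ge0$, the truncation only decreases the coagulation term in
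\eqref{eq:G}. Also $m'-G_r(\mu^j_0)\le U_0(r)$. Thus $\mu^j$ satisfies
\eqref{eq:sub}, and Lemma~\ref{lem:tail} gives
\[
\mu^j_t((2r_K,\infty))\le2\eps_K\qquad(t\le t_0)
\]
uniformly in $j$. The bound $|\cQ_j(\mu)[\phi]|\le L\sup|\phi|$ gives
\[
\mu^j_t((0,\delta])\le\mu_0((0,\delta])+L\delta t .
\]
It also shows that the functions $t\mapsto\int\psi\dd\mu^j_t$ are equi-Lipschitz
for each $\psi\in C_c((0,\infty))$. By the theorems of Arzel\`a--Ascoli and
Prokhorov, along a subsequence $\mu^j_t\to\mu_t$ narrowly on $E$ for every
$t\in[0,t_0]$. Each $\mu_t$ has mass $m$.

\emph{Step 3. Passage to the limit.}
Let $\phi$ be a test function as in Definition~\ref{def:weak}. The functions
\[
\frac{\phi(s)}s,\qquad \phi(s+\hat s)-\phi(s)-\phi(\hat s),\qquad
\int\bigl(\phi(zs)-z\phi(s)\bigr)B_s(\mathrm dz)
\]
are bounded and continuous, the last one by \ref{B1}. By tightness, the
contribution of $\{s+\hat s>j\}$ tends to zero. Hence
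$\cQ_j(\mu^j_t)[\phi]\to\cQ(\mu_t)[\phi]$ boundedly, and \eqref{eq:weak} holds for
$c_t=s^{-1}\mu_t$.
\end{proof}

\section{Comparison and uniqueness}\label{sec:unique}

\subsection{Monotone fragmentation}
For finite measures $\mu$ and $\nu$, put
\[
d_+(\mu,\nu)=\int_0^\infty\bigl(H_\mu(r)-H_\nu(r)\bigr)_+\frac{\mathrm dr}{r^2},
\qquad d(\mu,\nu)=d_+(\mu,\nu)+d_+(\nu,\mu).
\]

\begin{proposition}[Contraction]\label{prop:contract}
Suppose that the fragmentation is monotone. Let $\mu$ and $\tilde\mu$ be
mass-conserving solutions on $[0,T)$, of masses $m\le\tilde m$. Then
\[
d_+(\mu_t,\tilde\mu_t)\le d_+(\mu_0,\tilde\mu_0)\qquad(0\le t<T).
\]
In case \ref{E2}, the right-hand side may be multiplied by $e^{-t/2}$.
\end{proposition}

Tails are right-continuous. So ordered tails stay ordered, and two
mass-conserving solutions with the same datum coincide.

\begin{proof}
\emph{Step 1. The mass flux.}
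By Lemma~\ref{lem:basic} we may test with $s\one_{(0,r]}$. As the mass is constant,
this gives $\partial_tH_t(r)=J_r(\mu_t)$, where
\[
J_r(\nu)=\iint s\,\one_{\{s\le r<s+\hat s\}}\,\nu(\mathrm ds)\,\nu(\mathrm d\hat s)
-\int_{(r,\infty)}\Gamma_r\dd\nu .
\]
We have
\[
\int_s^{s+\hat s}s\,\frac{\mathrm dr}{r^2}=\frac{\hat s}{s+\hat s},\qquad
\int_0^s\Gamma_r(s)\frac{\mathrm dr}{r^2}
=\int zs\int_{zs}^s\frac{\mathrm dr}{r^2}\,B_s(\mathrm dz)=\frac{\kappa(s)}2 .
\]
By Tonelli's theorem, both terms of $J_r(\nu)$ are integrable against
$r^{-2}\mathrm dr$, with bounds depending only on $\nu(E)$ and $m_*$. Symmetrizing
in $s$ and $\hat s$, we get
\begin{equation}\label{eq:Jint}
\int_0^\infty J_r(\nu)\frac{\mathrm dr}{r^2}=\frac12\nu(E)^2-\frac12\int\kappa\dd\nu .
\end{equation}

\emph{Step 2. We show that if $H_\nu\le H_{\nu'}$ everywhere, with equality at $r$,
then $J_r(\nu)\le J_r(\nu')$.}
By the layer-cake formula, the ordering of the tails implies
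\begin{equation}\label{eq:order}
\int h\dd\nu\le\int h\dd\nu'
\qquad\text{for all bounded nondecreasing }h\ge0\text{ on }E .
\end{equation}
Let $\bar\nu=\frac12(\nu+\nu')$ and $C=(\bar\nu(E)+\beta)r$. Expanding the quadratic
term, we find $J_r(\nu')-J_r(\nu)=\int(h_1+h_2)\dd(\nu'-\nu)$, where
\begin{align*}
h_1(s)&=\int\hat s\,\one_{\{\hat s\le r<s+\hat s\}}\,\bar\nu(\mathrm d\hat s),\\
h_2(s)&=s\,\bar\nu((r-s,\infty))\,\one_{\{s\le r\}}
+\bigl(C-\Gamma_r(s)\bigr)\one_{\{s>r\}} .
\end{align*}
The added term $C\one_{\{s>r\}}$ contributes nothing, because
$H_\nu(r)=H_{\nu'}(r)$. The function $h_1$ is bounded, nonnegative and
nondecreasing. On $\{s\le r\}$, $h_2$ is nondecreasing with values in
$[0,r\bar\nu(E)]$. On $\{s>r\}$ it is nondecreasing by monotonicity of the
fragmentation, and it takes values in $[r\bar\nu(E),C]$ because
$0\le\Gamma_r\le\beta r$. So \eqref{eq:order} applies to $h_1+h_2$.

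\emph{Step 3. Conclusion.}
Write $\tilde H_t=H_{\tilde\mu_t}$. Let $\nu_t$ be the measure with tail
$\max\{H_t,\tilde H_t\}$. It is carried by $E$ and has mass $\tilde m$. For fixed $r$
and a.e.\ $t$,
\[
\partial_t\bigl(H_t(r)-\tilde H_t(r)\bigr)_+
=\one_{\{H_t(r)>\tilde H_t(r)\}}\bigl(J_r(\mu_t)-J_r(\tilde\mu_t)\bigr)
\le J_r(\nu_t)-J_r(\tilde\mu_t).
\]
To see the inequality, apply Step~2 to the pair $(\mu_t,\nu_t)$ if
$H_t(r)>\tilde H_t(r)$, and to the pair $(\tilde\mu_t,\nu_t)$ otherwise. Put
$y(t)=d_+(\mu_t,\tilde\mu_t)$. Integrating in time and against
$r^{-2}\mathrm dr$, and using \eqref{eq:Jint}, we obtain
\[
y(t)\le y(\tau)-\frac12\int_\tau^t\int\kappa\dd(\nu_\sigma-\tilde\mu_\sigma)\dd\sigma
\qquad(\tau\le t).
\]
The inner integral is nonnegative by \eqref{eq:order}, so $y$ is nonincreasing.

In case \ref{E2} we have $\kappa(s)=\int_1^sr^{-2}\dd r$, and
$H_\sigma=m\le\tilde m=\tilde H_\sigma$ on $(0,1)$. The inner integral then equals
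$y(\sigma)$. Hence $(1+\frac12(t-\tau))\,y(t)\le y(\tau)$. Iterating this over finer
and finer partitions of $[0,t]$ gives $y(t)\le e^{-t/2}y(0)$.
\end{proof}

\subsection{General fragmentation}

\begin{proposition}\label{prop:log}
If $\int\log(1+s)\dd\mu_0<\infty$, then for each $T<\infty$ there is at most one
mass-conserving solution on $[0,T]$ starting from $\mu_0$.
\end{proposition}

\begin{proof}
\emph{Step 1. We show that $m_2\in L^1(0,T)$ for any such solution.}
The function $U(r,t)=m-G_r(\mu_t)$ is continuous in $t$ and decreases to $0$ as
$r\to\infty$. By Dini's theorem, Lemma~\ref{lem:tail}(i) applies on $[0,T]$ for some
$\rho$. The logarithmic moment gives $\sum_kU_0(r_k)\le\sum_kH_0(r_k)<\infty$. Since
\[
m_2(t)=\int_0^\infty H_t(r)\dd r\le2r_0m+6\sum_{k\ge0}r_kH_t(2r_k),
\]
the claim follows by letting $K\to\infty$ in \eqref{eq:cesaro}.

\emph{Step 2. A Gronwall estimate.}
Define the measures $A(\mu,\nu)$ and $W\mu$ by
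\[
\int\psi\dd A(\mu,\nu)=\iint s\,\psi(s+\hat s)\,\mu(\mathrm ds)\,\nu(\mathrm d\hat s),
\qquad
\int\psi\dd W\mu=\iint zs\,\psi(zs)\,B_s(\mathrm dz)\,\mu(\mathrm ds),
\]
and let $\ell(s)=s\bigl(m+\int z\dd B_s\bigr)\le\Lambda s$. By Lemma~\ref{lem:basic}, a
mass-conserving solution satisfies $\partial_t\mu+\ell\mu=A(\mu,\mu)+W\mu$, in
integrated form on Borel subsets of each $(0,R]$. The difference
$w=\mu-\tilde\mu$ of two solutions therefore satisfies
\[
\partial_tw+\ell w=g:=A(w,\mu)+Ww+A(\tilde\mu,w),\qquad
\|g_t\|\le\int\ell\dd|w_t|+\tilde m_2(t)\|w_t\| ,
\]
where $\tilde m_2(t)=\int s\dd\tilde\mu_t$. As $\ell$ is bounded on each $(0,R]$ and
$w_0=0$, variation of constants gives
$|w_t|\le\int_0^te^{-\ell(t-\tau)}|g_\tau|\dd\tau$, where the exponent is the product
of $\ell=\ell(s)$ and $t-\tau$. By Tonelli's theorem,
\[
\|w_t\|+\int_0^t\!\int\ell\dd|w_\tau|\dd\tau\le\int_0^t\|g_\tau\|\dd\tau
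\le\int_0^t\!\int\ell\dd|w_\tau|\dd\tau+\int_0^t\tilde m_2(\tau)\|w_\tau\|\dd\tau .
\]
The double integral is finite by Step~1 and cancels. Gronwall's lemma gives $w=0$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:general}}\label{sec:proof}

It suffices to prove Theorem~\ref{thm:general}. In each part we argue by
induction on $\lceil m/m_*\rceil$.

\emph{Existence.}
By Proposition~\ref{prop:local}(i) and Zorn's lemma, there is a mass-conserving
solution on some $[0,T)$, $0<T\le\infty$, with no mass-conserving extension to any
$[0,T')$ with $T'>T$. If $T=\infty$ we are done. Otherwise, by \eqref{eq:TV},
$c_t-c_0$ converges in norm as $t\uparrow T$. This defines a nonnegative measure
$c_T$ of mass at most $m$, and $c$ is a weak solution on $[0,T]$. If $m_1(T)=m$,
Proposition~\ref{prop:local}(i) applied to $\mu_T$ contradicts maximality. So
Proposition~\ref{prop:jump} gives $m_1(T)=m-m_*>0$. This is impossible if
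$m\le m_*$. If $m>m_*$, the induction hypothesis provides a global admissible
solution starting from $c_T$, and we join the two solutions.

\emph{The mass.}
Let $c$ be a global admissible solution, and put $T_1=\sup\{t:m_1(t)=m\}$. By
Proposition~\ref{prop:local}(ii), $T_1>0$. Suppose that $T_1<\infty$. The same
proposition, applied at time $T_1$, excludes $m_1(T_1)=m$. Hence
$m_1(T_1)=m-m_*>0$ by Proposition~\ref{prop:jump}. It follows that $T_1=\infty$
when $m\le m_*$. When $m>m_*$, we have $T_1<\infty$ by
Proposition~\ref{prop:gel}, and the induction hypothesis applied to
$(c_{T_1+t})_{t\ge0}$ gives the remaining $n-1$ jumps.

\emph{Uniqueness.}
Suppose that the fragmentation is monotone. Let $c$ and $\tilde c$ be global
admissible solutions with the same datum, and let $T\le\infty$ be the smaller of
their first jump times. By Proposition~\ref{prop:contract} they agree on $[0,T)$.
If $T<\infty$, then $c_T=\tilde c_T$ by \eqref{eq:TV}. This common measure has mass
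$m-m_*$, so the induction hypothesis applies from time $T$ on. Finally, if
$m\le m_*$, all global admissible solutions conserve mass, and the last assertion
of (iii) follows from Proposition~\ref{prop:log}.
\qed

\section{Large-time behaviour below the critical mass}\label{sec:large}

Unless the initial mass is a multiple of $m_*$, the mass left after the last jump
lies in $(0,m_*)$. We now describe this regime. For the large-time behaviour of
the Bernstein transform in case \ref{E1} with $m=1$, see \cite{MTV}.

Let $D_\lambda\mu$ be the image of $\mu$ under $s\mapsto\lambda s$. A finite measure
$P$ on $(0,\infty)$ is a \emph{self-similar profile} if $\mu_t=D_{1/t}P$ is a weak
solution for $t>0$.

\begin{theorem}\label{thm:large}
Let $0<m<m_*$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item In case \ref{E3} with monotone fragmentation, and in particular in case
\ref{E1}, there is a unique self-similar profile $P_m$ of mass $m$. Every global
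admissible solution of mass $m$ satisfies $D_t\mu_t\to P_m$ narrowly as
$t\to\infty$. If $m_0(0)<\infty$, then $d(D_t\mu_t,P_m)\le m_0(0)/t$.
\item In case \ref{E2} there is a unique stationary solution $P_m$ of mass $m$.
Every global admissible solution of mass $m$ satisfies
$d(\mu_t,P_m)\le me^{-t/2}$.
\end{enumerate}
\end{theorem}

For \ref{E1}, profiles were constructed in \cite{LauSS} for $m<1/(4\log2)$, and
convergence was expected from the simulations in \cite{Pis}. Convergence in (ii)
was proved for $m<\frac12$ in \cite{JT}. The existence and uniqueness of the
equilibrium for $\frac12<m<1$ is part of Conjecture~2 there.

We temporarily allow mass at infinity. Let $\bar E=E\cup\{\infty\}$, and include
the point $\infty$ in all tails. Let $X_m$ be the set of measures on $\bar E$ of
mass $m$ with $\int s^{-1}\dd\mu<\infty$. The substitution $\xi=1/s$ maps $\bar E$
onto a closed subset of $[0,\infty)$. It turns $d$ into the $L^1$ distance between
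distribution functions, that is, the Wasserstein distance $W_1$. Hence $(X_m,d)$
is complete, and convergence in $d$ implies narrow convergence on $\bar E$
\cite[Chapter~6]{Villani}.

\begin{lemma}\label{lem:noatom}
Let $\mu^j$ be mass-conserving solutions for $t>0$, of masses at most $m<m_*$.
Suppose that $\mu^j_t\to\nu_t$ narrowly on $\bar E$ for each $t>0$, and that
$\Delta=\nu_t(\{\infty\})$ does not depend on $t$. Then $\Delta=0$ and $\nu$ is a
weak solution.
\end{lemma}

\begin{proof}
The integrands defining $G_r$, $\cC_r$ and $\cF_r$ extend to bounded continuous
functions on $\bar E$ or $\bar E^2$. Here $f_r(\infty)=\frac12m_*$, by
\eqref{eq:Fupper} and \eqref{eq:Flower}. So \eqref{eq:G} passes to the limit and
gives
\[
\Bigl|\int_1^2(\cF_r-\cC_r)(\nu_t)\dd t\Bigr|\le\frac mr .
\]
As $r\to\infty$, we have $f_r\to\frac12m_*\one_{\{\infty\}}$ and
$\chi(s/r,\hat s/r)\to\one_{\{s=\hat s=\infty\}}$ boundedly. Therefore
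$\Delta(m_*-\Delta)=0$, and $\Delta\le m<m_*$ forces $\Delta=0$. The convergence is
then narrow on $E$, and \eqref{eq:weak} passes to the limit as in
Proposition~\ref{prop:local}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
By Theorem~\ref{thm:general}, each datum of mass below $m_*$ generates a unique
global admissible solution, and this solution conserves mass.

\emph{Step 1. The discrete case.}
Here $d\le m$ on $X_m$. Proposition~\ref{prop:contract} gives
$d(\mu_{t+h},\mu_t)\le me^{-t/2}$ for all $h\ge0$, so $\mu_t$ converges in $X_m$ to
some $P_m$. Lemma~\ref{lem:noatom}, applied to $\mu^j_t=\mu_{j+t}$, shows that $P_m$
is a stationary solution on $\N$. Applying Proposition~\ref{prop:contract} to $P_m$
and any other solution of mass $m$ proves (ii).

\emph{Step 2. Case \ref{E3} with finite zeroth moment.}
Since $B_s$ does not depend on $s$, the family $t\mapsto D_\lambda\mu_{\lambda t}$ is a
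solution whenever $\mu$ is. Let $\mu$ and $\tilde\mu$ be solutions of mass $m$ with
finite initial zeroth moments. By \eqref{eq:TV} they stay in $X_m$.
Proposition~\ref{prop:contract} at time $1$, followed by the triangle inequality
through $m\delta_\infty$, gives
\[
d(D_\lambda\mu_\lambda,D_{\lambda'}\tilde\mu_{\lambda'})
\le d(D_\lambda\mu_0,D_{\lambda'}\tilde\mu_0)
\le\frac{m_0(0)}\lambda+\frac{\tilde m_0(0)}{\lambda'} .
\]
Hence $D_\lambda\mu_\lambda$ converges as $\lambda\to\infty$ to a limit $P_m\in X_m$ that
does not depend on the datum, and
$d(D_\lambda\mu_\lambda,P_m)\le m_0(0)/\lambda$. For each $t>0$ we then have
$D_\lambda\mu_{\lambda t}\to D_{1/t}P_m$. By Lemma~\ref{lem:noatom}, $P_m$ has no atom
at infinity and is a self-similar profile. Moreover, \eqref{eq:TV} gives
\begin{equation}\label{eq:Pmoment}
\int s^{-1}\dd P_m\le\liminf_{\lambda\to\infty}\frac{m_0(\lambda)}\lambda\le L .
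\end{equation}

\emph{Step 3. We show that $P_{m'}\to P_m$ narrowly as $m'\uparrow m$.}
Comparing the solutions that start from the measures $m'\delta_1$, we see that the
tail of $P_{m'}$ is nondecreasing in $m'$ and bounded by that of $P_m$. Together
with \eqref{eq:Pmoment}, this gives tightness on $(0,\infty)$. So $P_{m'}$ converges
narrowly to a measure $P$ of mass $m$ with $\int s^{-1}\dd P\le L$. By
Lemma~\ref{lem:noatom}, $P$ is a self-similar profile. The solution starting from
$P$ is thus $D_{1/(1+t)}P$, and Step~2 gives $D_{t/(1+t)}P\to P_m$. Hence $P=P_m$.

\emph{Step 4. General data.}
Let $\mu_0$ have mass $m$. Its tail lies above that of its restriction to
$(1/k,\infty)$, which has mass $m^{(k)}\uparrow m$. It lies below the tail of its
image under $s\mapsto\max\{s,1\}$, which has mass $m$. Both comparison data have
finite zeroth moment. By Proposition~\ref{prop:contract} and Step~2, for all large
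$k$ and all $r$ outside a countable set,
\[
H_{P_{m^{(k)}}}(r)\le\liminf_{t\to\infty}H_{D_t\mu_t}(r)
\le\limsup_{t\to\infty}H_{D_t\mu_t}(r)\le H_{P_m}(r).
\]
Letting $k\to\infty$ and using Step~3, we get $D_t\mu_t\to P_m$ narrowly. Finally, if
$P$ is any self-similar profile of mass $m$, this convergence applied to
$\mu_t=D_{1/(1+t)}P$ gives $P=P_m$.
\end{proof}

\begin{thebibliography}{ELMP03}

\bibitem[BC90]{BallCarr}
J.~M. Ball and J.~Carr,
\emph{The discrete coagulation-fragmentation equations: existence, uniqueness,
and density conservation}, J. Stat. Phys. \textbf{61} (1990), 203--234.

\bibitem[BLL19]{BLL}
J.~Banasiak, W.~Lamb, and Ph.~Lauren\c{c}ot,
\emph{Analytic Methods for Coagulation-Fragmentation Models}, Vols.~I and~II,
CRC Press, 2019.

\bibitem[BK08]{BK}
E.~Ben-Naim and P.~L. Krapivsky,
\emph{Phase transition with non-thermodynamic states in reversible
polymerization}, arXiv:0803.2875.

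\bibitem[CT80]{CT}
M.~G. Crandall and L.~Tartar,
\emph{Some relations between nonexpansive and order preserving mappings},
Proc. Amer. Math. Soc. \textbf{78} (1980), 385--390.

\bibitem[ELMP03]{ELMP}
M.~Escobedo, Ph.~Lauren\c{c}ot, S.~Mischler, and B.~Perthame,
\emph{Gelation and mass conservation in coagulation-fragmentation models},
J. Differential Equations \textbf{195} (2003), 143--174.

\bibitem[EMP02]{EMP}
M.~Escobedo, S.~Mischler, and B.~Perthame,
\emph{Gelation in coagulation and fragmentation models},
Comm. Math. Phys. \textbf{231} (2002), 157--188.

\bibitem[FL06]{FL}
N.~Fournier and Ph.~Lauren\c{c}ot,
\emph{Well-posedness of Smoluchowski's coagulation equation for a class of
homogeneous kernels}, J. Funct. Anal. \textbf{233} (2006), 351--379.

\bibitem[JT24]{JT}
J.~Jang and H.~V. Tran,
\emph{Discrete coagulation-fragmentation equations with multiplicative
coagulation kernel and constant fragmentation kernel}, arXiv:2409.17974.

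\bibitem[Lau19a]{Lau}
Ph.~Lauren\c{c}ot,
\emph{Mass-conserving solutions to coagulation-fragmentation equations with
balanced growth}, arXiv:1901.08313.

\bibitem[Lau19b]{LauSS}
Ph.~Lauren\c{c}ot,
\emph{Mass-conserving self-similar solutions to coagulation-fragmentation
equations}, arXiv:1902.04829.

\bibitem[LvR14]{LvR}
Ph.~Lauren\c{c}ot and H.~van Roessel,
\emph{Absence of gelation and self-similar behavior for a
coagulation-fragmentation equation}, arXiv:1407.1596.

\bibitem[MTV21]{MTV}
H.~Mitake, H.~V. Tran, and T.-S. Van,
\emph{Large time behavior for a Hamilton--Jacobi equation in a critical
coagulation-fragmentation model}, Commun. Math. Sci. \textbf{19} (2021).

\bibitem[Nor99]{Norris}
J.~R. Norris,
\emph{Smoluchowski's coagulation equation: uniqueness, nonuniqueness and a
hydrodynamic limit for the stochastic coalescent},
Ann. Appl. Probab. \textbf{9} (1999), 78--109.

\bibitem[Pis12]{Pis}
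V.~N. Piskunov,
\emph{The asymptotic behavior and self-similar solutions for disperse systems
with coagulation and fragmentation}, J. Phys. A \textbf{45} (2012), 235001.

\bibitem[SS01]{SS}
T.~Senba and T.~Suzuki,
\emph{Chemotactic collapse in a parabolic-elliptic system of mathematical
biology}, Adv. Differential Equations \textbf{6} (2001), 21--50.

\bibitem[Suz05]{Suzuki}
T.~Suzuki, \emph{Free Energy and Self-Interacting Particles}, Birkh\"auser, 2005.

\bibitem[TV22a]{TV}
H.~V. Tran and T.-S. Van,
\emph{Coagulation-fragmentation equations with multiplicative coagulation kernel
and constant fragmentation kernel},
Comm. Pure Appl. Math. \textbf{75} (2022), 1292--1331.

\bibitem[TV22b]{TVlocal}
H.~V. Tran and T.-S. Van,
\emph{Local mass-conserving solution for a critical coagulation-fragmentation
equation}, arXiv:2202.03394.

\bibitem[Van26]{Van}
T.-S.~P. Van,
\emph{A convexity-type invariant for the critical coagulation--fragmentation
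Hamilton--Jacobi equation}, arXiv:2607.02293.

\bibitem[VZ89]{VZ}
R.~D. Vigil and R.~M. Ziff,
\emph{On the stability of coagulation--fragmentation population balances},
J. Colloid Interface Sci. \textbf{133} (1989), 257--264.

\bibitem[Vil09]{Villani}
C.~Villani, \emph{Optimal Transport: Old and New}, Springer, 2009.

\end{thebibliography}

\end{document}
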